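\documentclass[12pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,paralist}

\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{im}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
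\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem*{main}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[Non-isolated curve and surface singularities]{The Representation Type of Non-isolated Curve and Surface Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Drozd and Greuel determined the Cohen--Macaulay representation type of reduced curve singularities, and Burban and Drozd showed that degenerate cusps are tame. We determine the type of every non-reduced curve singularity and every non-normal Cohen--Macaulay surface singularity over $\C$. We also prove the conjecture of Drozd, Greuel and Kashuba that a singular locus of dimension at least two forces wildness. In each case, wildness is detected in a finite-dimensional subquotient of an Ext-bimodule.
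\end{abstract}

\maketitle

\section{Introduction}

The representation type of a complete Cohen--Macaulay local ring measures the difficulty of classifying its maximal Cohen--Macaulay (MCM) modules. Roughly, the ring is tame if the indecomposable modules depend on at most one continuous parameter, and wild if their classification contains that of pairs of matrices. For isolated singularities of small dimension there is a large literature. Drozd--Greuel \cite{DG93} proved that a reduced curve singularity of infinite type is tame if it dominates a plane curve $T_{pq}$, and wild otherwise. Drozd--Greuel--Kashuba \cite{DGK} proved that log canonical normal surface singularities are tame. Fern\'andez de Bobadilla--Romano-Vel\'azquez \cite{FR} showed that all other normal Gorenstein surface singularities carry families of unbounded dimension.

This paper is about non-isolated singularities. Drozd, Greuel and Kashuba conjectured that a ring is wild whenever its singular locus has dimension greater than one \cite{DGK}, \cite[Conjecture 14.1(3)]{Dr03}. For a one-dimensional singular locus, Drozd \cite[\S14]{Dr03} noted that not even a conjectural answer was available, and expected very few such rings to be tame. Several classes have been settled. The hypersurfaces $A_\infty$ and $D_\infty$ have countable type \cite{BGS}. Burban--Drozd \cite{BD17} proved that degenerate cusps are tame, and Burban--Gnedin \cite{BG} did the same for the non-reduced curves $\C[[x,y,z]]/(xy,y^q-z^2)$ and $\C[[x,y,z]]/(xy,z^2)$. In the other direction, hypersurfaces of dimension at least two and multiplicity at least four are wild, by Bondarenko \cite{Bon} and Crabbe--Leuschke \cite{CL}. Graded modules over reduced standard graded rings are treated by Faenzi--Pons-Llopis \cite{FP}.

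We prove the conjecture, and we solve the problem of one-dimensional singular loci for curves and surfaces. The statement below collects Theorems \ref{T:big}, \ref{T:surface} and \ref{T:curve}. Our use of the word tame, which includes countable type, is made precise in \S\ref{SS:type}.

\begin{main}[The Representation Type of Non-isolated Singularities]
Let $R$ be a complete Cohen--Macaulay local $\C$-algebra with residue field $\C$.
\begin{enumerate}[(1)]
\item If $\dim\Sing R\geq 2$, then $R$ is wild.
\item Suppose that $\dim R=2$ and $R$ is not normal. Then $R$ is
\begin{enumerate}[(i)]
\item tame if it is reduced, has only nodes in codimension one, and its normalisation together with the conductor divisor is a log canonical pair,
\item wild otherwise.
\end{enumerate}
\item Suppose that $\dim R=1$ and $R$ is not reduced. Then $R$ is
\begin{enumerate}[(i)]
\item tame if it dominates $\C[[x,y]]/(f)$, where $f$ is one of
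\[y^2,\qquad xy^2,\qquad y^2(x^2+y^n)\ \ (n\geq 1),\qquad x^2y^2,\]
\item wild otherwise.
\end{enumerate}
\end{enumerate}
\end{main}

When the canonical class is $\mathbb{Q}$-Cartier, the condition in (2)(i) says that $R$ is semi-log-canonical. The main work lies in the wildness statements. The tame cases are reduced to the theorem of Burban--Drozd. We do not treat isolated singularities, nor rings of dimension at least three with one-dimensional singular locus.

Our strategy has a parallel in the work of Erdmann--Lim on descent algebras \cite{EL}. They prove an algebra wild by mapping it onto a small quotient, often the one with radical square zero, and reading off wildness from the Ext-quiver \cite[Lemma 2.4 and Corollary 2.7]{EL}. Quotients of $R$ of finite length have no MCM $R$-modules, so we work with the bimodule $E=\Ext^1_R(A,B)$ of two MCM modules instead. We show that any wild subquotient of $E$ lying deep enough in an adic filtration makes $R$ wild. Such subquotients can exist precisely because the singularity is not isolated. For (1), the Ext-quiver of $\m^NE$ has three parallel arrows when $N$ is large. For (2) and (3), we map $E$ onto lattices supported on the singular curve.

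Some ingredients have earlier sources. The growth of Ext-modules was used by Crabbe--Striuli \cite{CS} to build large indecomposable modules. Our use of the Artin--Rees lemma is in the spirit of Eisenbud \cite{Eis}. The flags in Lemma \ref{L:flag} are modelled on the study of vector bundles on singular curves by Drozd--Greuel \cite{DG01}, and the dimension count there is of the kind used by Popov--R\"ohrle \cite{PR}.

Section \ref{S:prelim} recalls what we need on matrix problems, nodal orders and degenerate cusps. Section \ref{S:Ext} proves the reduction to Ext-bimodules and derives two tests for wildness. Parts (1), (2) and (3) of the theorem are proved in Sections \ref{S:big}, \ref{S:surface} and \ref{S:curve}, respectively.

\section{Preliminaries}\label{S:prelim}

A \emph{singularity} is a complete Cohen--Macaulay local $\C$-algebra $(R,\m)$ with residue field $\C$. Modules are finitely generated, so the Krull--Schmidt theorem applies. We write $k(\p)$ for the residue field at a prime $\p$, and $\Sigma=\C\langle z_1,z_2\rangle$ for the free algebra. A general reference for MCM modules is \cite{LW}.

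\subsection{Representation type}\label{SS:type}

The singularity $R$ is \emph{wild} if there is an $(R,\Sigma)$-bimodule $\cM$, finitely generated as a bimodule and free over $\Sigma$, with the following property. The functor $\cM\otimes_\Sigma-$ takes finite-dimensional $\Sigma$-modules to MCM modules, and it preserves indecomposability and non-isomorphism.

A presentation of $R$ by power series involves countably many complex numbers. If a subfield $k_0\subset\C$ contains them, then $\Aut(\C/k_0)$ acts on $R$ through the coefficients, and hence on isomorphism classes of modules. We call $R$ \emph{tame} if there is a countable such $k_0$ with the following property: for each indecomposable MCM module $M$, there is $\lambda\in\C$ such that $M$ has a finite orbit under $\Aut(\C/k_0(\lambda))$. This holds whenever the indecomposables lie in countably many algebraic one-parameter families. We may always enlarge $k_0$, so any given homomorphism of singularities may be assumed to commute with the actions.

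We say that $R$ \emph{dominates} a singularity $R_0\subseteq R$ if $R$ is finite over $R_0$ and has the same total quotient ring.

\begin{lemma}\label{L:tame}\
\begin{enumerate}[(i)]
\item A tame singularity is not wild.
\item If $R$ dominates a tame singularity, then $R$ is tame.
\item Let $R\subseteq S$ be a finite extension which splits as a map of $R$-modules. If $S$ is a product of tame singularities of dimension two, then $R$ is tame.
\item If $\C[[x,y,z]]/(z^2-f(x,y))$ is tame, then so is $\C[[x,y]]/(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Suppose that $\cM$ exists. The one-dimensional $\Sigma$-modules give pairwise non-isomorphic indecomposables $M_z$ for $z\in\C^2$. They are the fibres of a finitely presented $R[z_1,z_2]$-module, which we may assume to be defined over $k_0$. Then $\gamma\in\Aut(\C/k_0)$ takes $M_z$ to $M_{\gamma z}$. If the coordinates of $z$ are algebraically independent over $k_0$, the orbit of $z$ under $\Aut(\C/k_0(\lambda))$ is infinite for every $\lambda$.

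(ii) Restriction from $R$ to $R_0$ is fully faithful on MCM modules.

(iii) Let $(-)^\dagger=\Hom_R(-,\omega_R)$. In dimension two, $N^\dagger$ is MCM for every $N$. Thus an indecomposable MCM $R$-module $M$ is a summand of the MCM $S$-module $(S\otimes_RM)^{\dagger\dagger}$, and hence of the restriction of an indecomposable one, say $N$. A finite orbit of $N$ gives a finite orbit of $M$, by the Krull--Schmidt theorem.

(iv) By Kn\"orrer \cite{Kn}, every MCM module over the curve is a summand of $N/zN$ for an MCM module $N$ over the surface. Now argue as in (iii).
\end{proof}

\subsection{Matrix problems}

Let $\Lambda_1,\Lambda_2$ be finite-dimensional algebras and let $\cY$ be a finite-dimensional $(\Lambda_2,\Lambda_1)$-bimodule. For projective right modules $P$ over $\Lambda_1$ and $Q$ over $\Lambda_2$, put $\cY(P,Q)=\Hom_{\Lambda_1}(P,Q\otimes_{\Lambda_2}\cY)$. The \emph{matrix problem} of $\cY$ is the category of triples $(P,Q,\xi)$ with $\xi\in\cY(P,Q)$. A morphism is a pair of maps $\delta\colon P\to P'$ and $\alpha\colon Q\to Q'$ with $\alpha\xi=\xi'\delta$. Indecomposable objects have local endomorphism rings. When $P$ and $Q$ are free of ranks $a$ and $b$, the isomorphism classes are the orbits of $\GL_b(\Lambda_2)\times\GL_a(\Lambda_1)$ on $\Mat_{b\times a}(\cY)$.

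\begin{theorem}[\cite{Dr80,CB88,CB90}]\label{T:Drozd}
One of the following holds.
\begin{enumerate}[(i)]
\item For each $P$ and $Q$, the indecomposable objects $(P,Q,\xi)$ lie, up to isomorphism, in finitely many algebraic families of dimension at most one.
\item There are $P_0$, $Q_0$ and $\xi\in\cY(P_0,Q_0)\otimes\Sigma$ such that $V\mapsto(P_0\otimes V,Q_0\otimes V,\xi(V))$ preserves indecomposability and non-isomorphism of finite-dimensional $\Sigma$-modules.
\end{enumerate}
\end{theorem}

In case (ii) we call $\cY$ \emph{wild}. Let $\kappa$ be the total number of summands in decompositions of $\Lambda_1$ and $\Lambda_2$ into indecomposable right modules. A \emph{large family} in $\cY$ is a morphism $Z\to\Mat_{b\times a}(\cY)$, with $Z$ an irreducible variety, such that the preimage of every orbit has codimension greater than $\kappa(a+b)$.

\begin{lemma}\label{L:count}
If $\cY$ has a large family, then $\cY$ is wild.
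\end{lemma}
\begin{proof}
Suppose that Theorem \ref{T:Drozd}(i) holds. An object of $\Mat_{b\times a}(\cY)$ has at most $\kappa(a+b)$ indecomposable summands. So finitely many families $Z_l\to\Mat_{b\times a}(\cY)$ of dimension at most $\kappa(a+b)$ together meet every orbit. For some $l$, the constructible set of pairs in $Z\times Z_l$ lying in the same orbit dominates $Z$. Its fibres over $Z_l$ have dimension less than $\dim Z-\kappa(a+b)$, which is a contradiction.
\end{proof}

\subsection{Nodal orders}

By an \emph{order} we mean a $\C[[x]]$-algebra $\Lambda$ which is free of finite rank. It is \emph{nodal} if $\Lambda[1/x]$ is semisimple and contains a hereditary order $H\supseteq\Lambda$ such that $\Rad H=\Rad\Lambda$ and $H\otimes_\Lambda U$ has length at most two over $\Lambda$ for every simple $\Lambda$-module $U$.

\begin{theorem}[\cite{Dr90}, see also \cite{BD04}]\label{T:nodal}
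If $\Lambda$ is not nodal, then the finite-dimensional algebra $\Lambda/x^n\Lambda$ is wild for some $n$.
\end{theorem}

Drozd states that the finite-dimensional $\Lambda$-modules are not tame. The form above follows from the tame--wild theorem for algebras \cite{Dr80}, since a module of dimension $n$ is killed by $x^n$.

\begin{lemma}\label{L:colength}
Let $O=\C[[t]]$ and let $\Lambda\subseteq\Mat_r(O)$ be a nodal order of finite codimension. Then this codimension is at most $r^2/2$.
\end{lemma}
\begin{proof}
Let $J=\Rad H$ and $h=\dim H/J$. Up to conjugacy, $H$ consists of the matrices over $O$ which are block triangular modulo $t$ \cite[\S39]{Rei}. So it has codimension $(r^2-h)/2$ in a maximal order. All maximal orders are conjugate and conjugation has determinant one, so the codimension of $\Lambda$ is the same in each maximal order containing it. It equals $(r^2-h)/2+h-\dim\Lambda/J$, and it suffices to show that $h\leq 2\dim\Lambda/J$.

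Let $e_i$ be primitive idempotents corresponding to the simple $\Lambda$-modules, let $d_i$ be the dimensions of these modules, and put $m_{ij}=\dim e_i(H/J)e_j$. Then $m_{ij}=m_{ji}$ as $H/J$ is semisimple, and $\sum_im_{ij}\leq 2$ as $\Lambda$ is nodal. Hence $h=\sum_{i,j} m_{ij}d_id_j\leq 2\sum_i d_i^2=2\dim\Lambda/J$.
\end{proof}

\subsection{Degenerate cusps}\label{SS:cusp}

A finite subgroup of $\GL_2(\C)$ is \emph{small} if it contains no reflections. Let $G$ be small and diagonal of order $n$. We call $\C[[u,v]]^G$ a \emph{toric germ}. Its restriction to either axis is a power series ring, in $u^n$ or $v^n$.

Take toric germs $S_j$ indexed by $j\in\mathbb{Z}/l$, where $l\geq 1$, and identify the second axis of $S_j$ with the first axis of $S_{j+1}$. The ring of all $(f_j)\in\prod_j S_j$ whose restrictions agree under these identifications is a \emph{degenerate cusp}. Up to isomorphism, it does not depend on the chosen isomorphisms between the axes. Indeed, the substitutions $u\mapsto u\,\varepsilon(u^n)$, with $\varepsilon$ a unit, commute with $G$. They fix one axis and induce every automorphism of the other.

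\begin{theorem}[\cite{BD17}]\label{T:BD}
The indecomposable MCM modules over a degenerate cusp are given by countably many strings and countably many one-parameter families of bands. In particular, degenerate cusps are tame.
\end{theorem}

\section{Subquotients of Ext-bimodules}\label{S:Ext}

In this section $A$ and $B$ are MCM $R$-modules, and $E=\Ext^1_R(A,B)$ is viewed as an $(\End B,\End A)$-bimodule. A sub-bimodule $\cE$ defines subspaces $\cE(P,Q)\subseteq\Ext^1_R(P,Q)$ for $P\in\add A$ and $Q\in\add B$.

We regard a finite-dimensional subquotient of $E$ as a bimodule over the quotients of $\End B$ and $\End A$ by a large power of $\m$. The projective modules over these quotients correspond to the modules in $\add B$ and $\add A$. In particular, $\kappa$ is the number of indecomposable summands of $A\oplus B$, and does not depend on the subquotient.

\subsection{General theory}

Fix an ideal $\fa\subseteq\m$, and a minimal free presentation of each indecomposable summand of $A\oplus B$. Taking direct sums, each $W\in\add(A\oplus B)$ gets a presentation $d\colon F_1\to F_0$. Given $W$ and $W'$, a \emph{cocycle} is a map $\eta\colon F_1\to F_0'$ with $\eta(\ker d)\subseteq\im d'$. For maps $p_i\colon F_i\to F_i'$, put $\partial p=p_0d-d'p_1$. Then $\Ext^1_R(W,W')$ is the module of cocycles modulo $\im\partial$.

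Let $\xi\in\fa^N\Ext^1_R(P,Q)$ with $N\geq1$, and represent it by a cocycle $\eta$ with entries in $\fa^N$. Put $W=Q\oplus P$, and regard $\xi$ as an element of $\Ext^1_R(W,W)$. The cokernel $M_\xi$ of $d+\eta$ is an extension of $P$ by $Q$, so it is MCM. Moreover, $M_\xi/\m M_\xi=F_0/\m F_0=W/\m W$.

\begin{lemma}\label{L:AR}
There is an integer $c\geq 0$, depending only on $A$, $B$ and $\fa$, such that the following holds for $N>c$. For each homomorphism $\varphi\colon M_\xi\to M_{\xi'}$, there is $\psi\colon W\to W'$ which agrees with $\varphi$ modulo $\m$ and satisfies
\[\psi\xi-\xi'\psi\in\fa^{2N-c}\Ext^1_R(W,W').\]
\end{lemma}
\begin{proof}
Let $c_1$ be an Artin--Rees number for two submodules of $\Hom(F_1,F_0')$, namely $\im\partial$ and the module of cocycles. Both inclusions are direct sums of those for pairs of indecomposables, so one $c_1$ serves for all $W$ and $W'$. Put $c=2c_1$.

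Lift $\varphi$ to $p=(p_0,p_1)$ with $p_0(d+\eta)=(d'+\eta')p_1$. Then $\partial p=\eta'p_1-p_0\eta$ has entries in $\fa^N$. Hence $\partial p=\partial r$ for some $r$ with entries in $\fa^{N-c_1}$. The pair $q=p-r$ satisfies $\partial q=0$, so it induces a map $\psi$, which agrees with $\varphi$ modulo $\m$. We have
\[q_0\eta-\eta'q_1+\partial r=\eta'r_1-r_0\eta.\]
The left side is a cocycle representing $\psi\xi-\xi'\psi$, and the right side has entries in $\fa^{2N-c_1}$. So this cocycle lies in $\fa^{2N-c}$ times the module of cocycles.
\end{proof}

The next result takes the place of the statement that an algebra with a wild quotient is wild.

\begin{proposition}\label{P:main}
Let $N>c$, and let
\[\fa^{2N-c}E\subseteq\cE'\subseteq\cE\subseteq\fa^NE\]
be sub-bimodules. If $\cE/\cE'$ is finite-dimensional and wild, then $R$ is wild.
\end{proposition}
\begin{proof}
Take a family as in Theorem \ref{T:Drozd}(ii); necessarily $P_0\neq0$. Lift it to $\xi\in\cE(P_0,Q_0)\otimes\Sigma$, and represent the coefficients of $\xi$ by cocycles with entries in $\fa^N$. The construction above gives an extension $\cM$ of $P_0\otimes\Sigma$ by $Q_0\otimes\Sigma$. It is free over $\Sigma$, and $\cM\otimes_\Sigma V=M_{\xi(V)}$.

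Let $V$ and $V'$ be indecomposable. Write $(P,Q,\xi)$ and $(P',Q',\xi')$ for the corresponding data, and use a bar for classes modulo $\cE'$. Given $\varphi\colon M_\xi\to M_{\xi'}$, write the map of Lemma \ref{L:AR} as
\[\psi=\begin{pmatrix}\alpha&\gamma\\ \beta&\delta\end{pmatrix}\colon Q\oplus P\to Q'\oplus P'.\]
Two components of the relation in that lemma are
\[\alpha\xi-\xi'\delta\in\fa^{2N-c}\Ext^1_R(P,Q'),\qquad \beta\xi\in\fa^{2N-c}\Ext^1_R(P,P').\]
By the first, $(\delta,\alpha)$ is a morphism in the matrix problem of $\cE/\cE'$.

We claim that $\beta$ lies in the radical of the module category. If not, there are an indecomposable $U$ and a map $\pi\colon P'\to U$ such that $\pi\beta$ is a split surjection. Then $U\in\add B$, and $\pi\beta\xi\in\cE'(P,U)$ by the second relation. So $(0,U,0)$ is a summand of $(P,Q,\bar\xi)$. This is impossible, since the latter is indecomposable and $P\neq0$. Thus $\psi$ is triangular modulo the radical. When $\dim V=\dim V'$, it follows that $\psi$ is invertible if and only if $\alpha$ and $\delta$ are.

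Suppose that $V=V'$. One of $(\delta,\alpha)$ and $1-(\delta,\alpha)$ is invertible, hence so is one of $\psi$ and $1-\psi$. By Nakayama's lemma, one of $\varphi$ and $1-\varphi$ is surjective, and therefore invertible. So $M_\xi$ is indecomposable.

Suppose now that $\varphi$ is an isomorphism. Counting generators gives $\dim V=\dim V'$, so $W\cong W'$. The map $\psi$ is surjective, hence invertible. Then $(\delta,\alpha)$ is an isomorphism, and $V\cong V'$. For decomposable $V$ and $V'$, apply the Krull--Schmidt theorem.
\end{proof}

Let $x\in\m$, and let $Y$ be an $(\End B,\End A)$-bimodule which is free of finite rank over $\C[[x]]$. We call $Y$ a \emph{generic quotient} of $E$ if there is a surjective bimodule homomorphism $\vartheta\colon E[1/x]\to Y[1/x]$.

\begin{corollary}\label{C:generic}
If $Y$ is a generic quotient of $E$ and $Y/x^nY$ has a large family for some $n$, then $R$ is wild.
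\end{corollary}
\begin{proof}
Take $\fa=(x)$, and write $\vartheta$ also for the induced map on $E$. Choose $c'\geq0$ with $x^{c'}Y\subseteq\vartheta(E)\subseteq x^{-c'}Y$. For $N>c+2c'+n$, put
\[\cE=x^NE\cap\vartheta^{-1}(x^{N+c'}Y),\qquad \cE'=x^NE\cap\vartheta^{-1}(x^{N+c'+n}Y).\]
Then $x^{2N-c}E\subseteq\cE'$ and $\cE/\cE'\cong Y/x^nY$. Apply Lemma \ref{L:count} and Proposition \ref{P:main}.
\end{proof}

\subsection{Two tests for wildness}

The first test applies when both sides act through the same order.

\begin{lemma}\label{L:order}
Let $\Lambda$ be an order over $\C[[x]]$ with algebra homomorphisms from $\End A$ and $\End B$ which make it a generic quotient of $E$. If $R$ is not wild, then $\Lambda$ is nodal.
\end{lemma}
\begin{proof}
Suppose that $\Lambda$ is not nodal. By Theorem \ref{T:nodal}, some $\Gamma=\Lambda/x^n\Lambda$ is wild. So there is an integer $w$ such that each point $V$ of $Z=\Mat_s(\C)^2$, viewed as a $\Sigma$-module, gives a right $\Gamma$-module $U$ of dimension $ws$. The module $U$ depends algebraically on $V$ and determines it up to conjugacy.

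Let $\lambda_1,\ldots,\lambda_e$ be a basis of $\Gamma$. Then $U$ is the cokernel of the matrix
\[\bigl(\lambda_1I-U(\lambda_1)\mid\cdots\mid\lambda_eI-U(\lambda_e)\bigr)\in\Mat_{ws\times ews}(\Gamma).\]
Matrices in the same orbit have isomorphic cokernels. So the preimage in $Z$ of an orbit has codimension at least $s^2$. The family is large for $s\gg0$, and Corollary \ref{C:generic} applies.
\end{proof}

The second test needs no information about the order through which $\End B$ acts. This matters for surfaces, where the two sides see different sheets through the double curve.

\begin{lemma}\label{L:flag}
Let $S$ be a commutative local finite $R$-algebra which is MCM over $R$. Let $G$ be a finite group of $R$-algebra automorphisms of $S$ such that $\End_RS$ is the skew group algebra $S*G$. Let
\[\nu\colon S\to T=\prod_{i=1}^s\C[[t_i]]\]
be a finite $G$-equivariant homomorphism, put $T_0=T^G$, and let $x\in\m$ be a non-zero-divisor on $T$. Assume that
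\begin{enumerate}[(a)]
\item $T[1/x]$ is a Galois algebra over $T_0[1/x]$ with group $G$, and
\item for some MCM module $B$ and some $R$-algebra homomorphism $\End B\to T_0$, the bimodule $Y=\Hom_{T_0}(T,T_0)$ is a generic quotient of $\Ext^1_R(S,B)$.
\end{enumerate}
If $R$ is not wild, then either $s=1$ and $\nu$ is onto, or $s=2$ and $\nu(S)=\{(f_1,f_2):f_1(0)=f_2(0)\}$.
\end{lemma}
\begin{proof}
Suppose that the conclusion fails. Write $\nu_i$ for the components of $\nu$. After renumbering and changing parameters, we are in one of three cases:
\begin{enumerate}[(I)]
\item $s\geq3$;
\item $\nu_1(S)\subseteq\C+t_1^2\C[[t_1]]$;
\item $s=2$, and $\nu_1\equiv\nu_2\pmod{t^2}$ when $t_1$ and $t_2$ are both identified with $t$.
\end{enumerate}
Indeed, if $s=2$ and both $\nu_i$ are onto, then $\nu(S)$ is the fibre product of the two factors over a common non-zero quotient. If this quotient is not $\C$, we have (III).

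\emph{Step 1: flags.} Let $\ol T=T/x^2T$, and let $\ol S$ be the image of $S$ in $\ol T$. For $\theta\in\GL_a(T)$, let $F_j(\theta)\subseteq T^a$ be spanned by the first $j$ columns of $\theta$. Let $\cW(\theta)$ be the module $\ol T^a$ together with the $\ol S$-submodule $\ol S^a$ and the images of the $F_j(\theta)$. Morphisms between such objects are matrices over $\ol S$ preserving the flags. For fixed $a$, these objects are modules over a finite-dimensional algebra, so the Krull--Schmidt theorem holds for them.

Let $a=3m$. We give a family $Z$ of matrices $\theta$ in which each isomorphism class of $\cW(\theta)$ has codimension at least $(m^2-3m)/2$.

In case (I), let $\theta$ be an arbitrary constant invertible matrix on each of the first three factors, and the identity on the others. As $S$ is local, an isomorphism gives one element of $\GL_a(\C)$ matching three pairs of complete flags in $\C^a$. The codimension is therefore at least $3a(a-1)/2-a^2=(a^2-3a)/2$.

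In cases (II) and (III), let $\theta$ be the identity on all factors but the first, where
\[\theta=1+t_1u,\qquad u=\begin{pmatrix}0&0&0\\u_1&0&0\\0&u_2&0\end{pmatrix},\qquad u_1,u_2\in\Mat_m(\C).\]
Let $h\colon\cW(\theta)\to\cW(\theta')$ be an isomorphism, equal to $h_0+t_1h_1$ modulo $t_1^2$ on the first factor. Then $h_1$ is upper triangular. In case (II) it is zero, and in case (III) this follows from the second factor. The matrix $\theta'^{-1}h\theta$ is upper triangular modulo $t_1^2$, hence so are $h_0$ and $h_0u-u'h_0$. If $b_1,b_2,b_3$ are the diagonal blocks of $h_0$, we get
\[b_2u_1=u_1'b_1,\qquad b_3u_2=u_2'b_2.\]
The $b_i$ are invertible and upper triangular. So the codimension is at least $2m^2-3m(m+1)/2=(m^2-3m)/2$.

\emph{Step 2: from matrices to flags.} By (a), $T$ is free of rank $|G|$ over $T_0$. For a basis $(\lambda_l)$, the determinant $\det(\sigma\lambda_l)_{\sigma,l}$ divides a power $x^{e_0}$. Put $e=e_0+2$ and $b=a|G|$, and fix a $T_0$-isomorphism $\jmath\colon T^a\to T_0^b$. Define
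\[g_\theta=\jmath\circ\diag(x^{(a-1)e},\ldots,x^e,1)\circ\theta^{-1}\in\Hom_{T_0}(T^a,T_0^b)=\Mat_{b\times a}(Y).\]
For $0\leq j\leq a$ we have
\[\{v\in T^a:g_\theta v\in x^{je}T_0^b\}+x^eT^a=F_{a-j}(\theta)+x^eT^a.\]
Suppose that $g_\theta$ and $g_{\theta'}$ lie in the same orbit modulo $x^{ae}$. Then $\alpha g_\theta\equiv g_{\theta'}h$ for some $\alpha\in\GL_b(T_0)$ and $h\in\GL_a(S*G)$. So $h$ maps $F_j(\theta)+x^eT^a$ onto $F_j(\theta')+x^eT^a$ for all $j$.

\emph{Step 3: removing the group.} Write $h=\sum_\sigma h_\sigma\sigma$ with $h_\sigma\in\Mat_a(S)$. For $v\in F_j(\theta)$ and each $l$, we have
\[\sum_\sigma\sigma(\lambda_l)\,h_\sigma\sigma(v)=h(\lambda_lv)\in F_j(\theta')+x^eT^a.\]
By Cramer's rule, $x^{e_0}h_\sigma\sigma(v)$ lies in the same submodule. Since $F_j(\theta')$ is a direct summand of $T^a$, we get $h_\sigma\sigma(v)\in F_j(\theta')+x^2T^a$. Thus $h_\sigma$ is a morphism $\cW(\sigma\theta)\to\cW(\theta')$.

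The same argument applies to $h^{-1}=\sum_\sigma h'_\sigma\sigma$, and shows that $\sigma(h'_{\sigma^{-1}})$ is a morphism $\cW(\theta')\to\cW(\sigma\theta)$. From $hh^{-1}=1$ we get $\sum_\sigma h_\sigma\,\sigma(h'_{\sigma^{-1}})=1$. So $\cW(\theta')$ is a summand of $\bigoplus_\sigma\cW(\sigma\theta)$, and for fixed $\theta$ it lies in one of finitely many isomorphism classes.

Consequently, for the family $\theta\mapsto g_\theta$ in $Y/x^{ae}Y$, the preimage of each orbit has codimension at least $(m^2-3m)/2$. This exceeds $\kappa(a+b)=3m\kappa(1+|G|)$ for $m\gg0$. By Corollary \ref{C:generic}, $R$ is wild.
\end{proof}

\section{The Representation Type when the Singular Locus has Dimension at Least Two}\label{S:big}

Here the Ext-quiver alone suffices.

\begin{theorem}\label{T:big}
If $\dim\Sing R\geq2$, then $R$ is wild.
\end{theorem}
\begin{proof}
Choose $\p\in\Sing R$ with $\dim R/\p\geq2$. Let $A$ be a $(\dim R)$th syzygy of $R/\p$ and let $B$ be a first syzygy of $A$. Both are MCM. As $R_\p$ is not regular, $A_\p$ is not free, and so $\Ext^1_R(A,B)_\p\neq0$. Passing to summands, we may assume that $A$ and $B$ are indecomposable and that $E$ has Krull dimension at least two.

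Take $\fa=\m$ and $N>c$, and put
\[\cE=\m^NE,\qquad\cE'=(\Rad\End B)\,\cE+\cE\,(\Rad\End A).\]
Then $\m^{2N-c}E\subseteq\m^{N+1}E\subseteq\cE'$. The number $h=\dim\cE/\cE'$ counts the arrows of the Ext-quiver of $\cE$, and the matrix problem is that of two vertices joined by $h$ parallel arrows.

By Nakayama's lemma, $\cE$ is generated by $h$ elements as a bimodule. Writing $\mu$ for the minimal number of generators over $R$, we obtain
\[\mu(\m^NE)\leq h\,\mu(\End A)\,\mu(\End B).\]
The left side tends to infinity with $N$, so we may assume that $h\geq3$. Then every orbit in $\Mat_{a\times a}(\cE/\cE')$ has codimension at least $(h-2)a^2$, and this family is large for $a\gg0$. Apply Lemma \ref{L:count} and Proposition \ref{P:main}.
\end{proof}

\section{The Representation Type of Non-normal Surface Singularities}\label{S:surface}

Let $R$ be a non-normal singularity of dimension two. If $R$ is not reduced, then it is not generically reduced, and it is wild by Theorem \ref{T:big}. In the lemmas below we therefore assume that $R$ is reduced. Let $\ol R=\prod_i\ol R_i$ be its normalisation.

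A singular prime $\p$ of height one is a \emph{node} if $\p R_\p$ is the Jacobson radical of $\ol R_\p$ and $\ol R_\p/\p R_\p$ has dimension two over $k(\p)$. Let $D_i\subset\Spec\ol R_i$ be the reduced curve formed by the height one primes lying over $\Sing R$. It is not empty, because $R$ is not normal and a Cohen--Macaulay local ring is connected in codimension one.

Since $D_i\neq\varnothing$, the pair $(\Spec\ol R_i,D_i)$ is \emph{log canonical} exactly when $\ol R_i\cong\C[[u,v]]^G$ for a small group $G$ and the reduced preimage of $D_i$ in the plane is smooth or an ordinary double point (see \cite[Theorem 4.15 and Proposition 5.20]{KM}). We use log canonicity only in this form.

\begin{theorem}\label{T:surface}
Let $R$ be a non-normal singularity of dimension two. Then $R$ is
\begin{enumerate}[(i)]
\item tame if it is reduced, all its singular primes of height one are nodes, and all pairs $(\Spec\ol R_i,D_i)$ are log canonical,
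\item wild otherwise.
\end{enumerate}
\end{theorem}

We first examine the generic points of the singular curve, then its closed point, and finally the tame cases. Fix $x\in\m$ outside all singular primes of height one. For any MCM modules $A$ and $B$, the module $E[1/x]$ is the sum of the localisations of $E$ at these primes.

Put $\cN=\Ext^1_R(\ol R,\ol R)$. It is a module over the commutative ring $\ol R\otimes_R\ol R$. For a prime $\q$ of $\ol R$, we write $\cN_\q$ for its localisation with respect to the action through the first argument of $\Ext$.

\begin{lemma}\label{L:N}
Let $\p$ be a singular prime of height one. If $\p$ is a node, then $\cN_\q\cong k(\q)$ for all $\q$ over $\p$. Otherwise, some $\cN_\q$ has length at least two over $\ol R_\q$.
\end{lemma}
\begin{proof}
In this proof we localise $R$ and $\ol R$ at $\p$. Let $\mathcal{K}$ be the total quotient ring, and let $I$ be the kernel of the multiplication $\ol R\otimes_R\ol R\to\ol R$. The module $I$ has finite length, and the multiplication splits over either factor. As $\mathcal{K}$ is an injective $R$-module, $\cN$ is the cokernel of $\Hom_R(\ol R,\mathcal{K})\to\Hom_R(\ol R,\mathcal{K}/\ol R)$. By adjunction,
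\[\cN\cong\Hom_{\ol R}(I,\mathcal{K}/\ol R),\]
where the maps are linear over the left factor. So $\cN$ is a Matlis dual of $I$, and they have the same composition factors over $\ol R\otimes_R\ol R$.

Over the right factor, $I\cong(\ol R/R)\otimes_R\ol R$. Thus $\cN_\q$ has the same length as $(\ol R/R)\otimes_R\ol R_\q$. For a node this length is one. Conversely, suppose that it is at most one for all $\q$. Then $\ol R/R$ is cyclic, so it is isomorphic to $R/\mathfrak{c}$, where $\mathfrak{c}$ is the conductor. Hence $I\cong\ol R/\mathfrak{c}$, and this ring is reduced. It follows that $\mathfrak{c}=\Rad\ol R=\p$ and $\ol R/R\cong k(\p)$, so $\p$ is a node.
\end{proof}

\begin{lemma}\label{L:node}
If $R$ is not wild, then every singular prime of height one is a node.
\end{lemma}
\begin{proof}
Otherwise, choose a prime $\q$ of some $\ol R_i$ such that $\cN_\q$ has length at least two. Take $A=\ol R_i$ and $B=\ol R$, which are their own endomorphism rings. Then $\cN_\q$ is a quotient of $E[1/x]$. As a module over $\ol R\otimes_R\ol R_\q$, it has a quotient of one of three kinds:
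\begin{enumerate}[(a)]
\item a simple module, which is a field $K_1$ with $[K_1:k(\q)]\geq2$;
\item a sum $K_1\oplus K_2$ of two simple modules;
\item a non-split module of length two.
\end{enumerate}
In cases (a) and (b), apply Lemma \ref{L:flag} with $S=\ol R_i$ and $G=1$, taking for $T$ the integral closure of $\C[[x]]$ in $K_1$ or in $K_1\times K_2$. The ring $\nu(S)=\ol R_i/\q$ is a domain with fraction field $k(\q)$. So $\nu$ is not onto in case (a), and its image is not a double point in case (b). Hence $R$ is wild.

In case (c), the module is cyclic, so it is a non-reduced quotient ring of $\ol R\otimes_R\ol R_\q$. The image $\Lambda$ of $\ol R\otimes_R\ol R_i$ in this ring is an order and a generic quotient of $E$. As $\Lambda[1/x]$ is not semisimple, $R$ is wild by Lemma \ref{L:order}.
\end{proof}

Let $U_i$ be the punctured spectrum of $\ol R_i$. A connected finite \'etale Galois cover of $U_i$, with group $G$, is the punctured spectrum of a normal local ring $S$ with $S^G=\ol R_i$.

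\begin{lemma}\label{L:cover}
If $R$ is not wild, then for every such $S$ the reduced preimage of $D_i$ in $\Spec S$ is smooth or an ordinary double point.
\end{lemma}
\begin{proof}
The ring $S$ is MCM over $R$. As the cover is \'etale in codimension one, Auslander's theorem \cite[Chapter 5]{LW} gives $\End_RS=\End_{\ol R_i}S=S*G$. Let $T$ be the normalisation of the preimage of $D_i$. Then $T_0[1/x]$ is the product of the fields $k(\q)$ over the generic points $\q$ of $D_i$, and $T[1/x]$ is the product of the $S\otimes_{\ol R_i}k(\q)$. This gives hypothesis (a) of Lemma \ref{L:flag}.

Take $B=\ol R$. By Lemmas \ref{L:N} and \ref{L:node}, $\cN_\q\cong k(\q)$. So $\End B=\ol R$ acts on $\bigoplus_\q\cN_\q$ through a homomorphism to $T_0[1/x]$. Its image is integral over $R$ and therefore lies in $T_0$. Since $S_\q$ is free over $\ol R_\q$, we have bimodule isomorphisms
\[\Ext^1_R(S,\ol R)_\q\cong\Hom_{\ol R_\q}(S_\q,\cN_\q)\cong\Hom_{k(\q)}(S\otimes_{\ol R_i}k(\q),k(\q)).\]
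Summing over $\q$ gives hypothesis (b). The conclusion of Lemma \ref{L:flag} is the assertion.
\end{proof}

\begin{lemma}\label{L:lc}
If $R$ is not wild, then each pair $(\Spec\ol R_i,D_i)$ is log canonical.
\end{lemma}
\begin{proof}
Let $\pi$ be the \'etale fundamental group of $U_i$. A branch of $D_i$ gives a map $\Spec\C((t))\to U_i$, and hence a closed procyclic subgroup $\pi_0\subseteq\pi$. In a cover with group $G$, the branches above the given one correspond to the cosets of the image of $\pi_0$ in $G$. By Lemma \ref{L:cover}, $[\pi:\pi_0]\leq2$.

We show that $\pi_0$ is finite. Let $X$ be the normal surface germ whose punctured spectrum is the cover with fundamental group $\pi_0$. The branch lifts to $X$. Let $\widetilde X$ be a resolution, with exceptional curve $\Theta$. By properness the branch extends to a map $\Spec\C[[t]]\to\widetilde X$, and its source is simply connected. So the surjection from $\pi_0$ to $\pi_1^{\text{\'et}}(\widetilde X)=\pi_1^{\text{\'et}}(\Theta)$ is trivial. In particular, $H_1(\Theta,\mathbb{Q})=0$.

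By \cite{Art}, $X$ is the completion of an algebraic germ, and $\pi_0$ is the profinite completion of the fundamental group of its link $\mathcal{L}$. Since the intersection form is non-degenerate, $H_1(\mathcal{L},\mathbb{Q})\cong H_1(\Theta,\mathbb{Q})$ \cite{Mum}. So $H_1(\mathcal{L},\mathbb{Z})$ is finite. As $\pi_0$ is abelian, it is finite too.

Thus $\pi$ is finite. Let $S$ correspond to the universal cover. A complete normal surface germ over $\C$ whose punctured spectrum has no non-trivial \'etale covers is regular \cite{Mum,Fle}. So $S\cong\C[[u,v]]$. The action of $\pi$ can be linearised, and it is small because the cover is \'etale in codimension one. Now apply Lemma \ref{L:cover} to $S$.
\end{proof}

\begin{lemma}\label{L:tameS}
Suppose that $R$ satisfies the conditions of Theorem \ref{T:surface}(i). Then $R$ dominates $S^\iota$, where $S$ is a product of degenerate cusps and $\iota$ is an involution. In particular, $R$ is tame.
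\end{lemma}
\begin{proof}
Write $\ol R_i=\C[[u,v]]^{G}$. By averaging, choose the equations of the branches of the preimage of $D_i$, and a second coordinate if there is only one branch, to be semi-invariant under the subgroup $G_0$ preserving each branch. If $G\neq G_0$, choose the two equations to be translates of one another under $G$. This leaves three cases:
\begin{enumerate}[(a)]
\item $\ol R_i$ is a toric germ and $D_i$ is one axis;
\item $\ol R_i$ is a toric germ and $D_i$ consists of both axes;
\item $[G:G_0]=2$, the ring $\C[[u,v]]^{G_0}$ is a toric germ, $G/G_0$ interchanges its axes, and $D_i$ is their image.
\end{enumerate}

For each node $\p$, the quadratic algebra $\ol R_\p/\p R_\p$ has an involution with fixed field $k(\p)$. Together these define an involution $\tau$ of the disjoint union of the normalised branches of the $D_i$. As $R$ is Cohen--Macaulay, membership in $R$ can be tested at primes of height one. Hence $R$ consists of the $f\in\ol R$ whose restriction to this union is $\tau$-invariant.

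In each component of type (a), add the second axis to the branches, and let $\tau$ act on it by $t\mapsto-t$. Let $R_0\subseteq R$ be the ring of functions whose restriction is invariant under the enlarged $\tau$. Now all components have type (b) or (c).

We construct a double cover $\ol S$ of $\ol R$ with an involution $\iota$. Over a component of type (b), take two copies of it, interchanged by $\iota$. Over a component of type (c), take $\C[[u,v]]^{G_0}$, with $\iota$ the generator of $G/G_0$. Then $\ol S$ is a product of toric germs and $\ol S^\iota=\ol R$. Above each branch $\beta$ lie two axes $\beta'$ and $\beta''$. They are interchanged by $\iota$, and each maps isomorphically to $\beta$.

If $\tau\beta\neq\beta$, use $\tau$ to glue $\beta'$ to $(\tau\beta)'$ and $\beta''$ to $(\tau\beta)''$. If $\tau\beta=\beta$, use $\tau$ to glue $\beta'$ to $\beta''$. Let $S\subset\ol S$ be the ring of functions compatible with these identifications. Each axis is glued to exactly one other axis, so the toric germs are arranged in cycles. By \S\ref{SS:cusp}, $S$ is a product of degenerate cusps. The gluing commutes with $\iota$, and $S^\iota=R_0$.

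Thus $R_0$ is a direct summand of $S$. It is a singularity with normalisation $\ol R$, so $R$ dominates it. The last assertion follows from Theorem \ref{T:BD} and Lemma \ref{L:tame}(ii),(iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:surface}]
Part (i) is Lemma \ref{L:tameS}. Part (ii) follows from Theorem \ref{T:big} and Lemmas \ref{L:node} and \ref{L:lc}.
\end{proof}

\begin{example}
Consider the fibre product of two copies of $\C[[u,v]]$ over $\C[[t]]$, where the maps send $(u,v)$ to $(t,0)$ and to $(t^2,t^3)$. This ring is Cohen--Macaulay, its normalisation is smooth, and its only singular prime of height one is a node. It is wild, because one of the curves $D_i$ has a cusp.
\end{example}

\section{The Representation Type of Non-reduced Curve Singularities}\label{S:curve}

\begin{theorem}\label{T:curve}
Let $R$ be a non-reduced singularity of dimension one. Then $R$ is
\begin{enumerate}[(i)]
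\item tame if it dominates $\C[[x,y]]/(y^2g)$, where $g$ is $1$, $x$, $x^2$ or $x^2+y^n$ with $n\geq1$,
\item wild otherwise.
\end{enumerate}
\end{theorem}

Fix a minimal prime $\p$ such that $R_\p$ is not a field. Let $O=\C[[t]]$ be the normalisation of $R/\p$, and let $K=k(\p)$. All the wild cases will follow from one numerical bound.

\begin{lemma}\label{L:bound}
Suppose that $R$ is not wild. Let $L_0$ be the quotient of $R_\p$ by a non-zero proper ideal, and let $L$ be an MCM module with $L_\p\cong L_0^r$. Let $\Lambda$ be the image of
\[\End_RL\to\Mat_r(L_0)\to\Mat_r(K).\]
If $\Lambda\subseteq\Mat_r(O)$, then its codimension is at most $r^2/2$.
\end{lemma}
\begin{proof}
Write $L_0=R_\p/\mathfrak{b}$. Then $\Ext^1_{R_\p}(L_0,L_0)=\Hom_{R_\p}(\mathfrak{b},L_0)\neq0$. The ring $\End L_0=L_0$ acts on both sides through $R_\p$, so this bimodule maps onto $K$. Hence $\Ext^1_R(L,L)_\p$ maps onto $\Mat_r(K)$. Taking for $x$ any parameter of $R$, we see that $\Lambda$ is a generic quotient of $\Ext^1_R(L,L)$. Apply Lemmas \ref{L:order} and \ref{L:colength}.
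\end{proof}

\begin{lemma}\label{L:double}
If $R$ is not wild, then $R/\p=O$ and $R_\p$ has length two.
\end{lemma}
\begin{proof}
Apply Lemma \ref{L:bound} to $L=R/\p$, with $L_0=K$ and $r=1$. The codimension of $R/\p$ in $O$ is at most $1/2$, so it is zero.

Suppose that $R_\p$ has length at least three. Choose a quotient ring $L_0$ of length two. Let $M$ be the image of $R$ in $L_0$, and put $J=\p M$. Then $M/J=O$ and $J^2=0$, and $J$ is an $O$-lattice in the one-dimensional $K$-space $\p L_0$. The subring $M'=M+t^{-3}J$ of $L_0$ is also an MCM module. All homomorphisms between $M$ and $M'$ are multiplications by elements of $M'$. If such an element maps $M'$ into $M$, then it maps $t^{-3}J$ into $J$, so its image in $O$ lies in $t^3O$. For $L=M\oplus M'$ we obtain
\[\Lambda\subseteq\begin{pmatrix}O&t^3O\\O&O\end{pmatrix}.\]
The codimension is at least three, contrary to Lemma \ref{L:bound} with $r=2$.
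\end{proof}

Let $R_1$ be the quotient of $R$ by the intersection of the primary components of $0$ at the minimal primes other than $\p$. If there are none, put $R_1=0$. Let $y$ be a general linear combination of generators of $\p$. Then $yR_1$ is a reduction of $\p R_1$, and $R_1$ is a free $\C[[y]]$-module of rank $m=\dim R_1/yR_1$.

\begin{lemma}\label{L:contact}
If $R$ is not wild, then $m\leq2$.
\end{lemma}
\begin{proof}
We may assume that $m>0$. Since $y$ generates a reduction, the subring $R_1'=R_1[\p/y]$ of the total quotient ring of $R_1$ is finite over $R_1$. It satisfies $\p R_1'=yR_1'$. So $\mathcal{A}=R_1'/yR_1'$ is an algebra of dimension $m$ over $\C$, and a module over $R/\p=O$. Choose an $O$-linear surjection $\phi\colon O^m\to\mathcal{A}$, and define
\[L=\{(u,f)\in O^m\oplus R_1':\phi(u)=f+yR_1'\}.\]
This is an MCM module with $L_\p\cong K^m$, and it projects onto both summands.

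The two summands have no minimal prime in common. Hence an endomorphism of $L$ is the restriction of a pair consisting of a matrix $\gamma\in\Mat_m(O)$ and an element of $\End_RR_1'=R_1'$. It follows that
\[\Lambda=\{\gamma\in\Mat_m(O):\phi\gamma\in\mathcal{A}\phi\}.\]
The map $\gamma\mapsto\phi\gamma$ is onto $\Hom_O(O^m,\mathcal{A})$, which has dimension $m^2$. The subspace $\mathcal{A}\phi$ has dimension $m$. So $\Lambda$ has codimension $m^2-m$. Lemma \ref{L:bound} gives $m^2-m\leq m^2/2$, that is, $m\leq2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:curve}]
(ii) Suppose that $R$ is not wild. By Lemma \ref{L:double}, the general element $y$ generates $\p R_\p$, and $y^2=0$ in $R_\p$. By Lemmas \ref{L:double} and \ref{L:contact}, a general $x\in\m$ generates the maximal ideal of $R/\p$, and also that of $R_1/yR_1$ if $m>0$. Then $R$ is finite over $\C[[x,y]]$, and
\[R_\p=\C((x))[y]/(y^2),\qquad R_1=\C[[x,y]]/(g),\]
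where $g$ is monic of degree $m$ in $x$ and $g(x,0)=x^m$. Since $R$ embeds in $R_\p\times R_1$ and $y\nmid g$, the image of $\C[[x,y]]$ in $R$ is $\C[[x,y]]/(y^2g)$. It has the same total quotient ring as $R$. If $m=0$, then $g=1$. If $m=1$, we may replace $x$ by $g$. If $m=2$, completing the square and multiplying $x$ and $g$ by units gives $g=x^2$ or $g=x^2+y^n$.

(i) By Lemma \ref{L:tame}(ii),(iv), it suffices to check that the surface $z^2=y^2g$ satisfies Theorem \ref{T:surface}(i). It is reduced, and its singular primes of height one are nodes. For $g=1$, its normalisation consists of two planes, each with one line. For $g=x^2$, it consists of two planes, each with both axes. In the other cases the normalisation is $w^2=g$, where $w=z/y$, and the conductor curve is $y=0$. For $g=x$, this is a plane with a line. For $g=x^2+y^n$, it is the toric germ $(w-x)(w+x)=y^n$ with both axes. All of these pairs are log canonical.
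\end{proof}

\end{document}
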